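# Variance and asymptotic normality of real Gaussian zeros: necessary and sufficient conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of growth of the variance of the number of zeros of every stationary Gaussian process on ℝ, with no mixing assumption. This proves the strong conjecture of Assaf, Buckley and Feldheim, and solves Lachièze-Rey's problem of characterising linear variance. We then give a necessary and sufficient condition on the spectral measure for the central limit theorem, valid whenever the variance is finite. Both results extend to linear statistics.

## 1. Introduction

Let $X$ be a continuous centred stationary Gaussian process on $\mathbb R$, with covariance $r(t)=\int e^{i\lambda t}\rho(d\lambda)$. Let $N$ be the counting measure of its zeros. The variance of $N([0,T])$ is finite exactly when $r''(0)$ exists and Geman's condition (G) holds [CL, Ge]. After rescaling, we assume throughout that
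$$r(0)=-r''(0)=1,\qquad \text{(G)}\ \int_0^1\frac{1+r''(t)}{t}\,dt<\infty,\qquad r\ne\cos .$$
In the excluded case $r=\cos$, the zeros form a shifted lattice and the variance is bounded.

A *test function* is a bounded, compactly supported, real Borel function $\varphi$ with $\int\varphi\neq0$. We abbreviate "bounded variation" to BV. Write $\varphi_T=\varphi(\cdot/T)$ and $N(\varphi)=\int\varphi\,dN$, and put
$$h=r+r'',\qquad H(T)=\int_0^Th(t)^2dt,\qquad \mu(d\lambda)=|1-\lambda^2|\,\rho(d\lambda).$$
For a finite measure $\alpha$ and the intervals $A_j=[j/T,(j+1)/T)$, define the $T$-dependent quantities
$$[\alpha]_2=\Big(\sum_{j\in\mathbb Z}\alpha(A_j)^2\Big)^{1/2},\qquad [\alpha]_\infty=\max_j\alpha(A_j).$$
Constants in $\lesssim$ and $\asymp$ may depend on $\rho$ and $\varphi$, but not on $T$.

### Previous results

Cuzick [Cu] and Slud [S1] proved linear variance and a central limit theorem (CLT) when $r,r''\in L^2$; see also [KL, AL, Ga1]. Lachièze-Rey [LR] proved, for piecewise continuous test functions, that the variance is always at least linear and that $h\in L^2$ is necessary for linearity. He left open the problem of finding a necessary and sufficient condition.

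The strongest variance result I know is due to Assaf, Buckley and Feldheim [ABF]. They proved
$$\operatorname{Var}N([0,T])\asymp\int_0^T(T-t)h(t)^2dt \tag{1}$$
under the mixing condition
$$\limsup_{t\to\infty}\max\{|r|+|r'|,\ |r'|+|r''|\}<1 .$$
Their lower bound holds without this condition. They also characterised quadratic growth, and found the leading constant when $r\to0$ and $h\notin L^2$. They conjectured that (1) holds under a weaker mixing condition (weak form), and indeed for every non-degenerate process (strong form).

Beyond $r,r''\in L^2$, Slud [S2] found non-Gaussian limits for certain regularly varying covariances. Sufficient conditions for related CLTs are given in [MN, Ga2]. Gass [Ga2] points out that a spectral criterion separating central from non-central behaviour of local functionals is missing.

### New results

**Theorem 1 (variance).**

**(a)** For every BV test function $\varphi$, as $T\to\infty$,
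$$\operatorname{Var}N(\varphi_T)\asymp TH(T)\asymp\int_0^T(T-t)h(t)^2dt\asymp T^2[\mu]_2^2 .$$
In particular, the strong conjecture of [ABF] holds.

**(b)** Let $v=\pi^{-2}\int_{\mathbb R}K\in(0,\infty]$, where $K\geq 0$ is the explicit function (2) with $c=r$. Then $v<\infty$ if and only if $r+r''\in L^2$. For every test function $\varphi$,
$$\liminf_{T\to\infty}T^{-1}\operatorname{Var}N(\varphi_T)=v\int\varphi^2 ,$$
and the lower limit is a limit if $\varphi$ is BV.

**(c)** If $h\notin L^2$ and $r(t)-\theta\cos t\to0$ for some $\theta\in[0,1)$, then
$$\operatorname{Var}N([0,T])\sim\frac1{\pi^2(1-\theta^2)}\int_0^T(T-t)h(t)^2dt .$$

Part (b) shows that the necessary condition of [LR] is sufficient, for all the test functions considered there. The case $\theta=0$ of (c) is in [ABF].

**Theorem 2 (asymptotic normality).** Let $\varphi$ be a BV test function, and put
$$\sigma_T^2=\operatorname{Var}N(\varphi_T),\qquad Y_T=\frac{N(\varphi_T)-\mathbf EN(\varphi_T)}{\sigma_T}.$$
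Then $Y_T$ converges in law to $\mathcal N(0,1)$ if and only if
$$\rho(\{-1,1\})=0\qquad\text{and}\qquad \text{(L)}\quad \lim_{T\to\infty}[\mu]_\infty/[\mu]_2=0 .$$
If $\rho$ has an atom anywhere, this convergence fails along every sequence $T\to\infty$.

Thus adding an atom at $\pm1$ never changes the order of the variance, but always destroys the CLT.

**Corollary 3.**

**(i)** If $r+r''\in L^2$, the CLT holds if and only if $\rho(\{-1,1\})=0$.

**(ii)** Let $r(t)=\prod_{k\ge1}\cos(a_kt)$, where $a_n>R_n:=\sum_{k>n}a_k>0$ for all $n\ge1$. Let $M$ be the least integer with $R_M\le1/T$. Then $\sigma_T^2\asymp T^22^{-M}$ and the CLT holds.

Part (ii) includes the maximally rigid example $a_k\propto1/k!$ of [LR], for which $\limsup|r|=1$. The lower bound on the variance in (ii) is in [ABF].

**Method.** In [ABF], a second derivative is removed from the covariance of each Wiener chaos, leaving a multiple of $h^2$. We make the same subtraction directly in the Kac–Rice formula. What remains is the Taylor remainder of a convex function, so it is nonnegative and has sharp pointwise bounds. A compactness argument then handles the times at which $|r|$ returns close to $1$.

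We write $\hat\varphi(\xi)=\int e^{i\xi t}\varphi(t)dt$ and $\varphi^\sharp(t)=\int\varphi(s)\varphi(s+t)ds$. The letters $Z,Z_i$ denote independent standard Gaussians, and $\gamma$ is their density. Derivatives of $X$ are mean-square derivatives. We use standard facts on Wiener chaos from [NP]: the product formula, Mehler's formula, integration by parts and hypercontractivity.

## 2. A positive kernel

Let $c$ be the Fourier transform of a symmetric measure $\rho_1$ with $0\le\rho_1\le\rho$. Write $X=X_1+X_2$, with independent summands having spectral measures $\rho_1$ and $\rho-\rho_1$. Resampling $X_2$ gives a copy $\tilde X$ of $X$, with zero measure $\tilde N$, and
$$\mathbf E X(s)\tilde X(t)=c(t-s),\qquad \operatorname{Cov}(N(\varphi),\tilde N(\varphi))=\operatorname{Var}\mathbf E[N(\varphi)\mid X_1].$$
Put
$$h_c=c+c'',\qquad \Delta_c=1-c^2-c'^2,\qquad b_c=\tfrac12\arcsin^2c .$$
Here $\Delta_c(t)=\operatorname{Var}(\tilde X(t)\mid X(0),X'(0))\ge0$. We omit the subscript when $c=r$, in which case $\tilde X=X$.

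If $|c(t)|=1$, then $c=r$ and $X(\cdot+t)=\pm X$. So the set $\mathcal P=\{|c|=1\}$ is empty or a discrete subgroup of $\mathbb R$, and $h_c=\Delta_c=0$ on it.

Fix $t\notin\mathcal P$ and condition on $X(0)=\tilde X(t)=0$. By Gaussian regression, $X'(0)$ and $\tilde X'(t)$ both have variance $w=\Delta_c/(1-c^2)$, and their covariance is
$$-c''-\frac{cc'^2}{1-c^2}=wc-h_c .$$
Their correlation is therefore $\kappa=c-h_c/w\in[-1,1]$. If $w=0$, then $h_c=0$ and we set $\kappa=c$. With $\Psi(x)=\sqrt{1-x^2}+x\arcsin x$, define
$$p_c=\frac{w\,\Psi(\kappa)}{\pi^2\sqrt{1-c^2}},\qquad K_c=\frac{w}{\sqrt{1-c^2}}\big[\Psi(\kappa)-\Psi(c)-\Psi'(c)(\kappa-c)\big]. \tag{2}$$
Set $K_c=0$ on $\mathcal P$. Finally, let
$$B(x,y)=\min\{x^2/y,\ |x|^{3/2}/y^{1/2}\},\qquad B(0,0)=0 .$$
This function increases in $|x|$, decreases in $y$, and is homogeneous of degree one.

**Lemma 4.** Off $\mathcal P$,
$$\pi^2p_c-1=K_c-b_c'',\qquad |b_c'|\le\frac\pi2,\qquad K_c\le\frac{\pi|h_c|}{\sqrt{1-c^2}}. \tag{3}$$
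Where $\Delta_c>0$, with $y_x=(1-x)c+x\kappa$,
$$K_c=\frac{h_c^2}{\Delta_c}\sqrt{1-c^2}\;J(c,\kappa),\qquad J(c,\kappa)=\int_0^1\frac{(1-x)\,dx}{\sqrt{1-y_x^2}}, \tag{4}$$
and $J$ is continuous on $(-1,1)\times[-1,1]$. Everywhere,
$$K_c\ge\tfrac12h_c^2,\qquad \tfrac14B(h_c,\Delta_c)\le K_c\le2B(h_c,\Delta_c). \tag{5}$$

*Proof.* For $a=\arcsin c$, differentiation gives $a'^2=1-w$ and $a''=-w\kappa/\sqrt{1-c^2}$. In particular $|b_c'|=|aa'|\le\pi/2$. Since $\Psi'=\arcsin$,
$$\Psi(c)+\Psi'(c)(\kappa-c)=\sqrt{1-c^2}+\kappa a .$$
Hence $K_c=\pi^2p_c-w+aa''=\pi^2p_c-1+b_c''$. The bracket in (2) is at most $\pi|\kappa-c|$, which completes (3).

Formula (4) is Taylor's formula, with $\Psi''(y)=(1-y^2)^{-1/2}$. By concavity, $1-y_x^2\ge(1-x)(1-c^2)$, so $J$ is continuous by dominated convergence. Since $J\ge1/2$ and $\Delta_c\le\sqrt{1-c^2}$, we get $K_c\ge h_c^2/2$.

Let $d=\max\{1-c^2,|\kappa-c|\}$. As $c,\kappa\in[-1,1]$, we have $1-|y_x|\ge x(1-x)|\kappa-c|$. Therefore
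$$x(1-x)\,d\le1-y_x^2\le3d,\qquad\text{and so}\qquad \frac1{2\sqrt3}\le J\sqrt d\le\frac\pi2 .$$
Since $\Delta_c^2\,d/(1-c^2)=\Delta_c\max\{\Delta_c,|h_c|\}$, formula (4) gives (5). Where $\Delta_c=0$, all terms in (5) vanish. ∎

The next lemma consists of classical Rice formulas. We include a proof because (G) does not imply that the paths are $C^1$.

**Lemma 5.**

(i) On $\{(s,t):t-s\notin\mathcal P\}$, the measure $\mathbf E[N\otimes\tilde N]$ has density $p_c(t-s)$.

(ii) If $u$ belongs to the Cameron–Martin space of $X$ (so that $u\in C^1$), the zeros of $X+u$ have intensity $g(u,u')$, where $g(x,y)=\gamma(x)\,\mathbf E|y+Z|$.

*Proof.* We have $\mathbf EN(I)=|I|/\pi$ [Y]. For a dyadic interval $I$, count the sign changes of $X$ along the grid of mesh $\delta=2^{-n}$ in $I$. This count increases with $n$, is at most $N(I)$, and has mean $|I|\arccos r(\delta)/(\pi\delta)\to|I|/\pi$. So it increases almost surely to $N(I)$. The same holds for $\tilde X$ and, by equivalence of laws, for $X+u$. By monotone convergence, it suffices to estimate the probability of a sign change in each of $d$ grid cells, where $d=2$ in (i) and $d=1$ in (ii).

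Let $\xi\in\mathbb R^d$ be the vector of values at the left endpoints, and $f$ its density. Write the vector of difference quotients as $A_\delta\xi+\zeta_\delta$, with $\zeta_\delta$ independent of $\xi$. As $\delta\to0$, the matrix $A_\delta$ stays bounded. The mean and covariance of $\zeta_\delta$ converge to those of $\zeta$, the vector of derivatives conditioned on $\xi=0$. Both statements are locally uniform in the positions of the cells.

The probability in question equals
$$\delta^d\int f(\delta x)\,\mathbf P\big(x_i(x_i+\delta(A_\delta x)_i+\zeta_{\delta,i})<0\text{ for all }i\big)\,dx .$$
For small $\delta$, the event forces $|x|\le2|\zeta_\delta|$. By dominated convergence, the integral tends locally uniformly to $f(0)\,\mathbf E\prod_i|\zeta_i|$. In (ii) this is $g(u,u')$. In (i) it is $p_c$, because $\mathbf E|\zeta_1\zeta_2|=2w\Psi(\kappa)/\pi$. ∎

The power series of $\arcsin^2$ has nonnegative summable coefficients. Hence $b_c$ is the Fourier transform of a positive measure $m_c$ of mass at most $\pi^2/8$.

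**Proposition 6.** We have $\sup_x\int_x^{x+1}K_c<\infty$. If $\varphi$ is bounded, Borel and $O(|t|^{-2})$ at infinity, then
$$\pi^2\operatorname{Cov}(N(\varphi_T),\tilde N(\varphi_T))=T\int\varphi^\sharp(t/T)K_c(t)\,dt+\mathcal R_c(T), \tag{6}$$
where
$$\mathcal R_c(T)=\int|T\xi\,\hat\varphi(T\xi)|^2\,m_c(d\xi)\ge0 .$$
If $\varphi$ is BV, then $\mathcal R_c(T)\le\pi^2\,\mathrm{TV}(\varphi)^2/8$. Moreover, for $\varphi\in C_c^\infty$ and $\tau\in\mathbb R$,
$$\pi^2\operatorname{Cov}\big(N(\varphi),N(\varphi(\cdot-\tau))\big)=\int\varphi^\sharp(t)K(\tau+t)\,dt-\int(\varphi^\sharp)''(t)\,b(\tau+t)\,dt. \tag{7}$$

*Proof.* The zero set is invariant under translation by $\mathcal P$. By Lemma 5, in the coordinates $(s,t-s)$ the measure $\mathbf E[N\otimes\tilde N]$ is therefore $ds\otimes\Lambda$, where
$$\Lambda=p_c\,dt+\pi^{-1}\sum_{p\in\mathcal P}\delta_p .$$

Near $0$, (3) gives $K(t)\lesssim|h(t)/t|$, which is integrable by (G). By periodicity, $K$ is integrable near every point of $\mathcal P$. So $K_c$ is locally integrable. Since $p_c\ge0$ and $b_c'$ is bounded, integrating (3) shows that $p_c$ is locally integrable too.

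At each point of $\mathcal P$, the function $b'$ jumps from $\pi/2$ to $-\pi/2$. Thus, in the sense of distributions,
$$\pi^2\Lambda-dt=K_c\,dt-b_c''. \tag{8}$$

Taking $c=r$ shows that $N([0,1])\in L^2$. By Cauchy–Schwarz, $\Lambda([x,x+1])$ is bounded in $x$. Integrating (8) gives the same property for $K_c\,dt$, and then for the measure $|b_c''|$.

Formula (7) follows from (8). So does (6) with $\varphi$ replaced by $\varphi*\eta_\epsilon$, where $\eta_\epsilon$ is a standard nonnegative mollifier. Now let $\epsilon\to0$. The integrals against $\Lambda$, $dt$ and $K_c\,dt$ converge by dominated convergence. The integral against $m_c$ converges by Fatou's lemma and $|\hat\eta_\epsilon|\le1$. The bound on $\mathcal R_c$ follows from $|\xi\hat\varphi(\xi)|\le\mathrm{TV}(\varphi)$. ∎

## 3. Proof of Theorem 1

By (5), $K\asymp h^2$ wherever $\Delta$ is bounded below. The following lemma controls the remaining times.

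**Lemma 7.** We have $H(1)>0$. For every $\eta>0$ there is $\delta>0$ such that
$$\int_0^TK\,\mathbf 1_{\{\Delta<\delta\}}\,dt\le\eta H(T)\qquad\text{for all }T\ge1 .$$

*Proof.* If $H(1)=0$, then $r=\cos$ near $0$. So $\int\lambda^4d\rho=1=\int\lambda^2d\rho$, which forces $\lambda^2=1$ $\rho$-a.e. This case is excluded.

*Step 1: if $\Delta(t_n)\to0$, then $|r(t_n)|\to1$.* We have
$$\Delta(t)=\int|e^{i\lambda t}-r(t)+i\lambda r'(t)|^2d\rho\ge\int\Big(1-\sqrt{r(t)^2+\lambda^2r'(t)^2}\Big)^2d\rho .$$
By Fatou's lemma, any limit point $(x,y)$ of $(r(t_n),r'(t_n))$ satisfies $x^2+\lambda^2y^2=1$ for $\rho$-a.e. $\lambda$. Since $\lambda^2$ is not $\rho$-a.e. constant, $y=0$ and $|x|=1$. In particular, $\Delta>0$ off $\mathcal P$.

*Step 2: if $\Delta(t_n)\to0$, then $K(t_n+\cdot)\to K$ in $L^1([-1,1])$.* Let $e_n$ be the sign of $r(t_n)$. Then
$$\int|e^{i\lambda t_n}-e_n|^2d\rho=2-2|r(t_n)|\to0 .$$
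Dominated convergence gives $\int(1+\lambda^2)|e^{i\lambda t_n}-e_n|\,d\rho\to0$. Hence $e_nr(t_n+\cdot)\to r$ uniformly, together with its first two derivatives. Consequently the translates by $t_n$ of $\Delta$, $h^2$ and $b$ converge uniformly to these same functions. By (4), $K(t_n+\cdot)\to K$ almost everywhere.

Choose $0\le\varphi\in C_c^\infty$ with $\varphi^\sharp>0$ on $[-1,1]$. By Cauchy–Schwarz, the left side of (7) is largest at $\tau=0$. Therefore
$$\limsup_n\int\varphi^\sharp K(t_n+\cdot)\le\int\varphi^\sharp K .$$
Since $K\ge0$, the lemmas of Fatou and Scheffé give the claim.

*Step 3.* We claim that for every $\eta'>0$ there is $\delta>0$ with
$$\int_j^{j+1}K\,\mathbf 1_{\{\Delta<\delta\}}\le\eta'\int_{j-1}^{j+2}h^2\qquad\text{for all }j\in\mathbb Z .$$
Otherwise the inequality fails for some $\delta_n\to0$ and $j_n$. There is then $t_n\in[j_n,j_n+1]$ with $\Delta(t_n)<\delta_n$. By Step 2, the right sides have lower limit at least $2\eta'H(1)>0$. The left sides are at most
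$$\int_{-1}^1K(t_n+s)\,\mathbf 1_{\{\Delta(t_n+s)<\delta_n\}}\,ds .$$
This tends to $0$ by Step 2, because the indicator tends to $0$ almost everywhere. The contradiction proves the claim.

Sum over $0\le j\le T$. Since $|h|\le2$, the total is at most $3\eta'(H(T)+12)\le3\eta'(1+12/H(1))\,H(T)$. ∎

Lemma 7 and (5) give
$$\tfrac12H(T)\le\int_0^TK\lesssim H(T)\qquad(T\ge1). \tag{9}$$

**Proof of (a).** Let $\varphi$ be any test function. Choose a nonzero Schwartz function $\psi\ge0$ with $\hat\psi$ supported in a compact neighbourhood of $0$ on which $\hat\varphi\ne0$. As $\psi$ is analytic, $\psi^\sharp>0$ everywhere. Also $\psi=\chi*\varphi$ for a Schwartz function $\chi$, so
$$N(\psi_T)=\int\chi(y)\,N(\varphi_T(\cdot-Ty))\,dy .$$
Minkowski's inequality, stationarity, (6) and (5) give, for each fixed $L$,
$$\operatorname{Var}N(\varphi_T)\ge\|\chi\|_1^{-2}\operatorname{Var}N(\psi_T)\gtrsim TH(LT). \tag{10}$$

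If $\varphi$ is BV and supported in an interval of length $L\ge1$, then (6) and (9) give $\operatorname{Var}N(\varphi_T)\lesssim TH(LT)$ for $T\geq 1$. Apply this to $\mathbf 1_{[0,1]}$ with $L=1$, and apply (10) with $L=2$. We obtain
$$H(2T)\lesssim H(T)\qquad(T\ge1). \tag{11}$$
Hence $\operatorname{Var}N(\varphi_T)\asymp TH(T)$. The second equivalence in (a) follows from (11) and
$$\tfrac T2H(T/2)\le\int_0^T(T-t)h^2\,dt\le TH(T).$$

For the third, note that $h$ is the Fourier transform of $(1-\lambda^2)\rho$. Thus
$$T\int\psi^\sharp(t/T)h(t)^2dt=T^2\iint|\hat\psi(T(x-y))|^2(1-x^2)(1-y^2)\,\rho(dx)\rho(dy).$$
The left side is $\asymp TH(T)$, by (11) and the rapid decay of $\psi^\sharp$. The integrand on the right can be negative only if $x$ and $y$ both lie within $O(1/T)$ of $\{-1,1\}$. There it is $O(T^{-2})$. So the right side equals
$$T^2\iint|\hat\psi(T(x-y))|^2\mu(dx)\mu(dy)+O(1).$$
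This double integral is $\lesssim[\mu]_2^2$ by Cauchy–Schwarz, since $\hat\psi$ has compact support. It is $\gtrsim[\mu]_2^2$ since $\hat\psi(0)\ne0$: cut each $A_j$ into a fixed large number of equal pieces, and keep only pairs $(x,y)$ in the same piece. As $TH(T)\to\infty$, (a) follows.

**Proof of (b).** By (9), $v>0$, and $v<\infty$ exactly when $h\in L^2$. If $v=\infty$, then (10) gives $T^{-1}\operatorname{Var}N(\varphi_T)\to\infty$.

If $v<\infty$, then $\pi^{-2}\int\varphi^\sharp(t/T)K(t)dt\to v\int\varphi^2$ by dominated convergence. By (6), this settles the BV case. For general $\varphi$, it remains to show that $\liminf\mathcal R(T)/T=0$.

Put $\omega(x)=x\,m(\{|\xi|\ge x\})$. Then $\omega(0+)=0$. Also $\omega$ is bounded, since the truncation inequality and (3) give
$$m(\{|\xi|\ge2/u\})\le\frac1u\int_{-u}^u(b(0)-b(t))\,dt\le\frac{\pi u}2 .$$
By Fubini's theorem,
$$\frac1U\int_U^{2U}\frac{\mathcal R(T)}T\,dT\le2\int|\xi|\int_{U|\xi|}^{2U|\xi|}|\hat\varphi(y)|^2dy\;m(d\xi)\le4\int_0^\infty|\hat\varphi(y)|^2\,\omega\Big(\frac y{2U}\Big)dy .$$
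This tends to $0$ as $U\to\infty$, by dominated convergence.

**Proof of (c).** Since $r''$ is uniformly continuous, the first two derivatives of $r-\theta\cos$ also tend to $0$. Hence $h\to0$, $\Delta\to1-\theta^2$, $\kappa-r\to0$ and $\limsup|r|<1$. By (4),
$$K(t)=(1+o(1))\frac{h(t)^2}{2(1-\theta^2)} .$$
By (6), $\operatorname{Var}N([0,T])=2\pi^{-2}\int_0^T(T-t)K\,dt+O(1)$. Any bounded range of $t$ contributes $O(T)$, which is negligible because $h\notin L^2$. ∎

## 4. Wiener chaos estimates

From now on, $\varphi$ is a BV test function and, without loss of generality, $\int\varphi>0$. By Theorem 1, $\sigma_T\asymp T[\mu]_2\to\infty$.

Write $X(t)=I_1(e^{i\lambda t})$, where $I_n$ denotes the multiple integral over the real Hilbert space $\{f\in L^2(\rho):f(-\lambda)=\overline{f(\lambda)}\}$. The chaos expansion of [S1, KL] takes the form
$$N(\varphi_T)-\mathbf EN(\varphi_T)=\sum_{n\ge1}I_n(k_n),\qquad k_n(\lambda)=\frac1{n!}\,\widehat{\varphi_T}(\lambda_1+\dots+\lambda_n)\,P_n(\lambda),$$
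where $P_n=D_1\cdots D_n\,g(0,0)$ and $D_j=\partial_x+i\lambda_j\partial_y$.

To verify it under our assumptions, put $u(t)=\mathbf E[X(t)I_1(f)]$. The Cameron–Martin formula and Lemma 5(ii) give
$$\mathbf E\big[N(\varphi_T)\,e^{zI_1(f)-z^2\|f\|^2/2}\big]=\int\varphi_T(t)\,g(zu(t),zu'(t))\,dt .$$
Comparing powers of $z$ identifies the kernels. The odd ones vanish, and $P_2=-(1+\lambda_1\lambda_2)/\pi$.

Let $Y_T^Q=\sigma_T^{-1}\sum_{n\le Q}I_n(k_n)$.

**Lemma 8.** $\displaystyle\lim_{Q\to\infty}\limsup_{T\to\infty}\|Y_T-Y_T^Q\|_{L^2}=0$.

*Proof.* Fix $\eta>0$, take $\delta$ from Lemma 7, and let $c=ar$ with $0<a<1$. Then $h_c=ah$ and $\Delta_c\ge\Delta$, so $K_c\le8K$ by (5).

The factor multiplying $h_c^2$ in (4) is uniformly continuous on the compact set of triples $(c,c',c'')$ with $\Delta_c\ge\delta$ and $|\kappa|\le1$. So for $a$ close to $1$, we have $|K-K_c|\le\eta h^2$ on $\{\Delta\ge\delta\}$. Altogether,
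$$\int_0^T|K-K_c|\le9\eta H(T)\qquad(T\ge1).$$
By Mehler's formula, (6) and (11),
$$\sum_n(1-a^n)\operatorname{Var}I_n(k_n)=\sigma_T^2-\operatorname{Cov}(N(\varphi_T),\tilde N(\varphi_T))\le C\eta\,\sigma_T^2+O(1),$$
with $C$ independent of $\eta$. Now take $Q$ with $a^Q\le1/2$. ∎

Write $\langle\lambda\rangle=\sqrt{1+\lambda^2}$.

**Lemma 9.** For $n\ge2$,
$$|P_n|\le C_n\Big(\Big|\sum_l\lambda_l\Big|\prod_l\langle\lambda_l\rangle+\sum_{j\ne k}|1-\lambda_j^2|^{1/2}|1-\lambda_k^2|^{1/2}\prod_{l\ne j,k}\langle\lambda_l\rangle\Big).$$

*Proof.* The function $\ell(y)=\mathbf E|y+Z|$ satisfies $\ell''=\ell-y\ell'=2\gamma$. Hence, for smooth $u$,
$$g_x(u,u')-\frac d{dt}g_y(u,u')=-2\gamma(u)\gamma(u')\,(u+u'').$$
Since $g$ and $\gamma$ extend to entire functions, this also holds for $u=\sum_{j=2}^nz_je^{i\lambda_jt}$. Taking the coefficient of $z_2\cdots z_n$ at $t=0$ gives
$$P_n=i\Big(\sum_{l=1}^n\lambda_l\Big)D_2\cdots D_n\,g_y(0,0)-2\sum_{k=2}^n(1-\lambda_k^2)\Big(\prod_{l\ne1,k}D_l\Big)(\gamma\otimes\gamma)(0,0).$$
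As $P_n$ is symmetric, we may assume that $|1-\lambda_j^2|$ is largest at $j=1$. Then $|1-\lambda_k^2|\le|1-\lambda_1^2|^{1/2}|1-\lambda_k^2|^{1/2}$, and the bound follows. ∎

**Lemma 10.** Let $\alpha,\beta$ be finite measures on $\mathbb R$, and let $R\ge1$. The operator $L^2(\beta)\to L^2(\alpha)$ with kernel $|\widehat{\varphi_T}(x+y)|$ has norm at most
$$C_\varphi T\Big(R\,[\alpha]_\infty^{1/2}[\beta]_\infty^{1/2}+R^{-1/2}[\alpha*\beta]_\infty^{1/2}\Big).$$

*Proof.* On $A_i\times A_j$ the kernel is at most $CT/(1+|i+j|)$, because $\varphi$ is BV. For fixed $l$, the blocks with $i+j=l$ form an orthogonal direct sum, of norm at most $CT([\alpha]_\infty[\beta]_\infty)^{1/2}$. Sum this over $|l|\le R$.

The remaining part has squared Hilbert–Schmidt norm at most
$$C^2T^2\sum_{|l|>R}l^{-2}\sum_i\alpha(A_i)\beta(A_{l-i}).$$
The inner sum is at most $(\alpha*\beta)(A_l\cup A_{l+1})\le2[\alpha*\beta]_\infty$. ∎

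For the rest of this section, assume that
$$\rho=\tfrac\theta2(\delta_1+\delta_{-1})+\rho_0,\qquad 0\le\theta<1,\qquad \rho_0\text{ has no atoms}. \tag{12}$$
Accordingly $X=S+W$, where $S(t)=\sqrt\theta\,(Z_1\cos t+Z_2\sin t)$ is independent of $W$.

For fixed $S$, the variable $Y_T^Q$ is a sum $\sum_{q=0}^QI_q(f_q)$ of multiple integrals of $W$. Each $f_q$ is a linear combination of the kernels
$$\sigma_T^{-1}k_n(e_1,\dots,e_{n-q},\,\cdot\,),\qquad e_i=\pm1,\quad q\le n\le Q, \tag{13}$$
with coefficients that depend on $S$ but not on $T$. If $\theta=0$, then simply $f_q=k_q/\sigma_T$. Since $\|k_n\|\le\sigma_T$, each $f_q$ stays bounded in $L^2(\rho_0^{\otimes q})$ as $T\to\infty$.

Splitting the variables of a kernel $f$ into two nonempty groups turns it into an integral operator. Let $\|f\|_*$ be the largest norm of these operators.

**Lemma 11.** For fixed $S$ and $3\le q\le Q$, we have $\|f_q\|_*\to0$ as $T\to\infty$. If $\theta=0$, then $\|f_2\|_*\to0$ if and only if (L) holds.

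*Proof.* Let $q\geq2$, and bound the kernel (13) by Lemma 9. Since $|\xi\,\widehat{\varphi_T}(\xi)|\le\mathrm{TV}(\varphi)$, the first term has Hilbert–Schmidt norm $O(1/\sigma_T)$. In the sum over $j\ne k$, a term vanishes if $\lambda_j$ or $\lambda_k$ is one of the frozen variables $e_i$.

In each remaining term, absorb the weights into the measures, and push each group of variables forward by its sum. This gives $\sigma_T^{-1}$ times an operator as in Lemma 10. Up to a translation, $\alpha$ and $\beta$ are convolution products, with at least one factor each and $q$ factors in total. Two factors equal $\mu$, and the others equal $\nu=(1+\lambda^2)\rho_0$.

For any finite measures $\alpha',\beta'$, the bound
$$(\alpha'*\beta')(A_l)\le\sum_i\alpha'(A_i)\,\beta'(A_{l-i-1}\cup A_{l-i})$$
gives
$$[\alpha'*\beta']_\infty\le2[\alpha']_2[\beta']_2,\qquad [\alpha'*\beta']_\infty\le2[\alpha']_\infty\,\beta'(\mathbb R).$$
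Hence $[\alpha*\beta]_\infty\lesssim[\mu]_2^2$. For $q\ge3$, we also have
$$[\alpha]_\infty[\beta]_\infty\lesssim[\mu]_2^2\,[\nu]_2 .$$
Indeed, if both factors $\mu$ lie on one side, that side is $\lesssim[\mu]_2^2$ and the other is $\lesssim[\nu]_2$. If they lie on opposite sides, one side contains both $\mu$ and $\nu$. That side is $\lesssim[\mu]_2[\nu]_2$, and the other is $\lesssim[\mu]_2$.

Since $\sigma_T\asymp T[\mu]_2$, Lemma 10 yields
$$\|f_q\|_*\lesssim\sigma_T^{-1}+R\,[\nu]_2^{1/2}+R^{-1/2}\qquad(q\ge3).$$
As $\nu$ is finite and has no atoms, $[\nu]_2^2\le\nu(\mathbb R)[\nu]_\infty\to0$. Let $T\to\infty$ and then $R\to\infty$.

For $q=2$ and $\theta=0$, the same argument gives
$$\|f_2\|_*\lesssim\sigma_T^{-1}+R\,[\mu]_\infty/[\mu]_2+R^{-1/2}.$$
So (L) implies $\|f_2\|_*\to0$.

For the converse, fix $\epsilon>0$ with $\operatorname{Re}\hat\varphi\ge\hat\varphi(0)/2$ on $[-\epsilon,\epsilon]$. Cut the interval $A_j$ of largest $\mu$-mass into boundedly many intervals of length at most $\epsilon/T$, none having $\pm1$ in its interior. One of them, $A$, satisfies $\mu(A)\gtrsim[\mu]_\infty$. On $A\times A$, the function $1-xy$ does not change sign, and
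$$(1-xy)^2=(1-x^2)(1-y^2)+(x-y)^2\ge|1-x^2|\,|1-y^2| .$$
Test the kernel $k_2(x,-y)=-\widehat{\varphi_T}(x-y)(1-xy)/(2\pi)$ on both sides against $\mathbf 1_A(x)|1-x^2|^{1/2}$. This function has squared norm $\mu(A)$, and the result has modulus $\gtrsim T\mu(A)^2$. Hence $\|f_2\|_*\gtrsim[\mu]_\infty/[\mu]_2$. ∎

For $Y\in L^2$, expand in the chaoses of $W$ given $S$, and write
$$Y=\mathbf E[Y\mid S]+G+F,$$
where $G$ collects orders $1$ and $2$, and $F$ collects orders at least $3$. With $Z$ independent of $(S,W)$, put
$$Y^\circ=G+\operatorname{Var}(F\mid S)^{1/2}Z .$$
The map $Y\mapsto Y^\circ$ is $1$-Lipschitz in $L^2$.

The next lemma is an instance of the asymptotic independence principle of [NR]. We prove it by the characteristic function method of [NO].

**Lemma 12.** For each $z\in\mathbb R$, we have $\mathbf Ee^{izY_T}-\mathbf Ee^{izY_T^\circ}\to0$. Also $\mathbf E[Y_T\mid S]\to0$ in $L^2$.

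*Proof.* For $c=\theta\cos$ we have $h_c=0$, and so $K_c=0$. By (6), $\operatorname{Var}\mathbf E[N(\varphi_T)\mid S]=O(1)$, which proves the second claim.

By Lemma 8, it suffices to prove the first claim with $Y_T$ replaced by $Y_T^Q-\mathbf E[Y_T^Q\mid S]=G+F$. By dominated convergence, we may also fix $S$.

Let $\Phi(u)=\mathbf Ee^{iz(G+uF)}$, and let $\nabla$ be the Malliavin derivative. Integration by parts gives
$$\Phi'(u)=-z^2\,\mathbf E\big[\Gamma_ue^{iz(G+uF)}\big],\qquad \Gamma_u=\sum_{q=3}^Q\frac1q\big\langle\nabla I_q(f_q),\nabla(G+uF)\big\rangle .$$
Here $\mathbf E\Gamma_u=u\operatorname{Var}F$. By the product formula, $\Gamma_u-\mathbf E\Gamma_u$ is a linear combination of multiple integrals of contractions $f_q\otimes_jf_l$, where
$$q\ge3,\qquad 1\le j\le\min(q,l),\qquad j<\max(q,l).$$
Each contraction has norm at most $\|f_{\max(q,l)}\|_*\,\|f_{\min(q,l)}\|$, which tends to $0$ by Lemma 11.

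Therefore $\Phi'(u)=-z^2u\operatorname{Var}(F)\,\Phi(u)+o(1)$, uniformly on $[0,1]$. Solving gives $\Phi(1)=e^{-z^2\operatorname{Var}(F)/2}\,\Phi(0)+o(1)$, as required. ∎

## 5. Proof of Theorem 2

**Atoms outside $\{-1,1\}$.** If $\rho$ has such an atom, then $[\mu]_\infty\asymp[\mu]_2\asymp1$. So (L) fails and $\sigma_T\asymp T$.

By the mean ergodic theorem, there is a random variable $\Xi\ge0$ with $N(\varphi_T)/T\to\Xi\int\varphi$ in $L^2$. This holds first for step functions, and then for BV functions by uniform approximation. Thus $Y_T$ converges to a variable that is bounded below, and so is not $\mathcal N(0,1)$. We may now assume (12).

**Sufficiency.** Suppose that $\theta=0$ and (L) holds. Diagonalising $f_2$ gives
$$Y_T^\circ=\sum_ia_i(Z_i^2-1)+dZ .$$
This variable has variance $1$, and $\max_i|a_i|=\|f_2\|_*\to0$ by Lemma 11. Lyapunov's CLT and Lemma 12 give $Y_T\to\mathcal N(0,1)$ in law.

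**Necessity.** Suppose that $Y_T\to\mathcal N(0,1)$ in law along a sequence. All limits below are along this sequence. By Lemma 12, $Y_T^\circ$ has the same limit.

*Step 1: the conditional variance concentrates.* Put
$$V_T=V_T(S)=\operatorname{Var}(Y_T\mid S)=\operatorname{Var}(Y_T^\circ\mid S).$$
By Lemma 12, $\mathbf EV_T\to1$. Each $Y_T^Q$ is bounded in $L^4$ by hypercontractivity, so Lemma 8 shows that
$$\epsilon_M:=\limsup\mathbf E\big[V_T\mathbf 1_{\{V_T>M\}}\big]\longrightarrow0\qquad(M\to\infty).$$

Given $S$, the variable $Y_T^\circ$ has the law of a sum $\sum_i\big(a_i(Z_i^2-1)+d_iZ_i\big)$. Therefore
$$\mathbf E[(Y_T^\circ)^4\mid S]=3V_T^2+48\sum_i(a_i^4+a_i^2d_i^2),\qquad \mathbf E[(Y_T^\circ)^6\mid S]\le CV_T^3. \tag{14}$$
The second bound makes $(Y_T^\circ)^4\mathbf 1_{\{V_T\le M\}}$ uniformly integrable. Convergence in law then implies
$$\limsup\mathbf E\big[(Y_T^\circ)^4\mathbf 1_{\{V_T\le M\}}\big]\le3. \tag{15}$$
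By (14), $\limsup\mathbf E[V_T^2\mathbf 1_{\{V_T\le M\}}]\le1$. Expanding the square gives
$$\limsup\mathbf E\big[(V_T-1)^2\mathbf 1_{\{V_T\le M\}}\big]\le2\epsilon_M .$$
Since $\mathbf P(V_T>M)\le1/M$, we conclude that $V_T\to1$ in probability.

*Step 2: $\theta=0$.* Suppose that $\theta>0$, and let $\beta>1$. The laws of $S$ and $\beta S$ are equivalent, so $V_T(\beta S)\to1$ in probability. Let $N_\beta$ be the zero measure of $\beta S+W$. By Fatou's lemma,
$$\liminf\sigma_T^{-2}\operatorname{Var}N_\beta(\varphi_T)\ge\liminf\mathbf EV_T(\beta S)\ge1. \tag{16}$$

On the other hand, the normalised covariance of $\beta S+W$ is
$$r_\beta=(1-\epsilon)\cos+\,\epsilon r,\qquad \epsilon=(\beta^2\theta+1-\theta)^{-1},$$
and it satisfies our standing assumptions. Its associated functions satisfy $h_\beta=\epsilon h$ and, by concavity of $1-x^2-y^2$, also $\Delta_\beta\ge\epsilon\Delta$. By (5) and the homogeneity of $B$,
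$$K_\beta\le2B(\epsilon h,\epsilon\Delta)\le8\epsilon K .$$
Now (6), (9) and Theorem 1(a) give
$$\operatorname{Var}N_\beta(\varphi_T)\le C\epsilon\,\sigma_T^2+O(1),$$
with $C$ independent of $\beta$. For large $\beta$, this contradicts (16).

*Step 3: (L) holds.* Since $\theta=0$, we have $V_T=1$. By (14) and (15), $\sum_ia_i^4\to0$, so $\|f_2\|_*\to0$. If the CLT holds as $T\to\infty$, this is true along every sequence, and Lemma 11 gives (L). ∎

**Proof of Corollary 3.** (i) If $h\in L^2$, then $\mu$ has a density $f\in L^2$. By Cauchy–Schwarz,
$$T[\mu]_\infty^2\le\max_j\int_{A_j}f^2\to0 .$$
By Theorem 1(a), $T[\mu]_2^2\asymp1$. So (L) holds, and Theorem 2 applies.

(ii) Rescale so that $\sum a_k^2=1$. The measure $\rho$ is the law of $\sum\pm a_k$. It has compact support, so (G) holds.

It is carried by $2^{M-1}$ disjoint intervals of length $2R_{M-1}>2/T$, each of mass $2^{1-M}$. Hence $[\mu]_\infty\lesssim[\rho]_\infty\lesssim2^{-M}$. Since $M\to\infty$, the measure $\rho$ has no atoms.

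It is also carried by $2^M$ intervals of length at most $2/T$, so only $O(2^M)$ of the $A_j$ have positive mass. By Cauchy–Schwarz,
$$2^{-M}\lesssim[\mu]_2^2\le\mu(\mathbb R)[\mu]_\infty\lesssim2^{-M}.$$
Thus $[\mu]_\infty/[\mu]_2\lesssim2^{-M/2}\to0$. Theorems 1 and 2 finish the proof. ∎
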